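\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\s}{{*}}
\title{Symmetric independent families of curves with the fewest regions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct, for every $n\ge2$, a rotationally symmetric independent family of $n$ convex curves with exactly
$2+n(N_n-2)$ regions, where $N_n$ is the number of binary necklaces of length $n$. Gr\"unbaum proposed such families in
1999 as the substitute for symmetric Venn diagrams when $n$ is composite. He showed that no smaller number of regions is
possible and asked whether this number is always attained. We also determine when it is attained by a simple family,
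one with only two curves through each crossing: exactly when $n$ is odd or $n=2$. The simple families are grown by lens
insertions in the dual quadrangulation, two necklaces at a time. For even $n\ge4$ they are excluded by a parity argument.
\end{abstract}

\section{Statement}
An \emph{independent family} is a family of $n\ge2$ Jordan curves in the plane, any two meeting in finitely many points,
such that for each set $S$ of curves some region lies inside the curves of $S$ and outside the others. Here a
\emph{region} is a component of the complement of the curves. If there are only $2^n$ regions, the family is a Venn
diagram. A family is \emph{symmetric} if its curves are the images of one curve under the rotations by multiples of
$2\pi/n$ about a point. It is \emph{simple} if no three curves have a common point and two curves cross wherever they meet.

A symmetric Venn diagram requires $n$ to be prime \cite{Hen63,WW08}. For general $n$, Gr\"unbaum \cite{Gru99} showed that
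a symmetric independent family has at least
\[
M(n)=2+n(N_n-2),\qquad N_n=\frac1n\sum_{d\mid n}\varphi(d)\,2^{n/d},
\]
regions, and asked whether this bound is attained for every $n$. The number $N_n$ counts \emph{necklaces}, that is, binary
words of length $n$ up to rotation. For prime $n$ we have $M(n)=2^n$, and Griggs, Killian and Savage \cite{GKS04} answered
the question by constructing symmetric Venn diagrams. For composite $n$ we know only of solutions in small cases:
Gr\"unbaum's for $n=4$ and $6$, and Jiang's for $n\le16$ \cite{Jia03}. The method of \cite{GKS04,Jia03} needs a symmetric
chain decomposition of the necklace poset with an additional cover property. Jordan \cite{Jor10} proved that a symmetric
chain decomposition exists for all $n$ (see also \cite{Dha12}), but that theorem does not supply the cover property.
The diagrams of \cite{GKS04} are far from simple, and they were partly simplified in \cite{KRSW04}. Simple symmetric Venn
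diagrams have been published for the primes up to 23, those with 11 and 13 curves by Mamakani and Ruskey \cite{MR14} and
those with 17, 19 and 23 curves by Dzoba \cite{Dzo26}.

\begin{theorem}\label{thm:all}
For every $n\ge2$ there is a symmetric independent family of $n$ convex polygons with exactly $M(n)$ regions.
\end{theorem}

\begin{theorem}\label{thm:simple}
A simple symmetric independent family of $n$ curves with exactly $M(n)$ regions exists if and only if $n$ is odd or $n=2$.
When it exists, its curves can be taken to be convex polygons.
\end{theorem}

Both existence proofs are constructive. Section~\ref{sec:encoding} reduces them to the construction of a plane graph, and
Section~\ref{sec:all} proves Theorem~\ref{thm:all}. Sections~\ref{sec:method}--\ref{sec:exceptional} prove
Theorem~\ref{thm:simple} for odd $n$, and Section~\ref{sec:even} proves it for even $n$.

\section{Encoding}\label{sec:encoding}
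As in \cite{GKS04}, we describe one $n$th of the dual map. A \emph{sector} is a plane graph without multiple edges whose
vertices are labelled by words in $\{0,1\}^n$, with the following properties.
\begin{itemize}
\item A vertex whose label has $w$ ones is drawn at height $w$. Each edge is an upward arc joining two labels that differ
in one position, called its \emph{direction}.
\item The left boundary is the path $L$ through the words $1^w0^{n-w}$, $0\le w\le n$. The right boundary has the same two
ends, the \emph{poles}, and is the cyclic shift of $L$ by some $s$ coprime to $n$.
\item Every vertex other than a pole has a neighbour above it and a neighbour below it.
\end{itemize}
A nonconstant cyclic word splits uniquely into \emph{blocks} $1^a0^b$ with $a,b\ge1$. The inner vertices of $L$ represent
the necklaces with one block. We call a sector \emph{complete} if the labels of its interior vertices consist of exactly
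one representative of each necklace with at least two blocks. A \emph{square} is a face of length four whose labels form a
2-dimensional subcube.

\begin{proposition}\label{prop:sector}
A complete sector gives a symmetric independent family of $n$ convex polygons with $M(n)$ regions. If all its inner faces
are squares, the family is simple.
\end{proposition}

\begin{proof}
This is the usual convex drawing of a monotone diagram \cite{BGR99}. Directed upwards, the sector is a plane acyclic graph
with one source and one sink, both on the outer face. In such a graph each inner face is bounded by two internally
disjoint directed paths with the same ends, and the dual directed from left to right is acyclic \cite{TT86}. So we can
sweep an upward path between the poles from the left boundary to the right boundary, one face at a time. Each path in the
sweep orders the $n$ positions by the time at which they are set to 1. Passing a face permutes a consecutive stretch of
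this order. Concatenating the sweeps of the $n$ shifts of the sector by $0,s,2s,\dots$ gives a cyclic sequence in which
paths and faces alternate.

Take equally spaced rays from the origin, one for each term of this sequence, and a large number $R$. On the ray of a path,
polygon $i$ has a vertex at distance $R+p$, where $p$ is the place of $i$ in the order. On the ray of a face, the polygons
in the affected stretch share one vertex, at the mean of their distances, and the others keep their distances. For large
$R$ all the polygons are convex. The rotation by $2\pi/n$ carries polygon $i$ to polygon $i+s$.

The polygons cut the ray of a path into $n+1$ intervals, one for each vertex of the path, and the label of that vertex
records which polygons the interval lies outside. At a face, the intervals of the inner vertices of its left side close up,
those of its right side open, and all others continue. Thus the regions correspond to the vertices of the $n$ glued
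sectors. Every word occurs as a label, and there are $2+n(N_n-2)$ vertices. At a square exactly two polygons meet, and they
exchange places.
\end{proof}

\section{Any number of curves}\label{sec:all}
We use the blocks of \cite{GKS04} and their idea of attaching chains to earlier chains. Our chains need not be symmetric,
and this allows ties between rotations to be broken arbitrarily.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Represent each necklace with at least two blocks by a rotation that ends with a longest block, chosen to have as few ones
as possible among the longest blocks. The representative is $V1^h0^k$, where $h,k\ge1$ and $V$ is a nonempty
concatenation of blocks. If $h\ge2$, then $V1^{h-1}0^{k+1}$ is also a representative, because its last block is the only
permitted choice. So for fixed $V$ the values of $h$ that occur are $1,\dots,J(V)$ for some $J(V)\ge0$. Call $V$
\emph{used} if $J(V)>0$. If all blocks of $V$ are shorter than $n-|V|$, then $J(V)=n-|V|-1$, and we call $V$
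\emph{saturated}. Let $K(V)$ be the chain of the words $V1^h0^{n-|V|-h}$, indexed by $h=0,\dots,J(V)$. For the empty word
let $K=L$.

Write a used $V$ as $W1^a0$, where $a\ge0$ and $W$ is empty or ends in 0, and call it the $a$th \emph{child} of $W$. The
blocks of $W$ have length at most $n-|V|<n-|W|$, so $W$ is empty or saturated. The first element of $K(V)$ is element $a$
of $K(W)$. The last element of $K(V)$ is adjacent in the cube to element $a+1+J(V)$ of $K(W)$. Adding this edge makes
$K(V)$ an upward path with both ends on $K(W)$, the \emph{ear} of $V$. Its inner vertices are the representatives
$V1^h0^k$.

If $W1^{a'}0$ is used and $1\le a<a'$, then $W1^a0$ is saturated, so its ear ends at element $n-|W|-1$ of $K(W)$. No ear
ends higher than this. Hence the ears of the children with $a\ge1$ span nested intervals of $K(W)$, and they can be drawn
without crossings just to the right of $K(W)$. The ear of the child with $a=0$, if there is one, is drawn just to the left.
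The empty word has no such child.

Start with $L$ and its shift by 1, and add the ears in order of increasing $|W|$, each time in a sufficiently thin
neighbourhood of $K(W)$. The result is a complete sector, and Proposition~\ref{prop:sector} applies.
\end{proof}

\section{Method for simple families}\label{sec:method}
From here to the end of Section~\ref{sec:exceptional}, $n$ is odd. A word with one star denotes an edge of the cube, and a
word with two stars denotes a square.

\paragraph{Lenses and ladders.} Let $E$ be an edge of a sector. Let $E^-$ be a parallel edge obtained by clearing a bit $c$,
and $E^+$ a parallel edge obtained by setting a bit $a$. Suppose that the two faces at $E$ are the squares $E^-\cup E$ and
$E\cup E^+$. Delete the edge $E$, keeping its ends. In the resulting hexagon draw the edge $E'$ obtained from $E^-$ by
setting $a$, and join each end of $E'$ to the corresponding ends of $E^-$ and $E^+$. This replaces two faces of a 3-cube by
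the other four, and the result is a sector with two more vertices. We say that the move \emph{creates} $E'$. In the glued
map it is a lens insertion performed at all $n$ rotations at once, one of the moves of Dzoba's search \cite{Dzo26}.

A \emph{ladder} with \emph{order} $(w_1,\dots,w_p)$ is a sequence of parallel edges $E_0,\dots,E_p$ in which $E_t$ arises
from $E_{t-1}$ by setting bit $w_t$ and each $E_{t-1}\cup E_t$ is a face (compare \cite{BKMRV25}). A lens insertion at
$E_t$ gives a ladder in whose order $w_t$ and $w_{t+1}$ are swapped. It also leaves two \emph{side faces}: the squares in
the directions $w_t,w_{t+1}$ whose lowest vertices are the two ends of $E_{t-1}$. Later swaps in the same ladder do not
disturb them.

\paragraph{The starting sector.} Begin with the order $(1,2,\dots,n)$ of $L$. By adjacent swaps move 2 to the right past
$3,\dots,n-1$, then move 1 past the same positions, and then move $n$ to the left past 2 and 1. Each swap adds a square on
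the right. The final order is $(3,\dots,n,1,2)$, so we obtain a sector with $s=2$. Its interior vertices are the words
$101^h0^k$ with $h,k\ge1$.

\paragraph{Growth.} For a word $q$ beginning with 1, let $q^-$ be $q$ without its last letter, and put
\[
D(q,h)=q\s01^h0^k\quad(h\ge1),\qquad
\Lambda(q)=\{q\s1^i\s0^k: i\ge0\},\qquad
\Lambda'(q)=\{q\s01^i\s0^k: i\ge0\}.
\]
In each case $k\ge1$ is determined by the total length $n$. We call $q$ the \emph{prefix} of the edge $D(q,h)$. The
\emph{cap} of $q$ is the square $q\s\s1^{n-|q|-3}0$. Given a set $\mathcal D$ of edges $D(q,h)$, call a prefix $q$ with
$|q|\le n-4$ \emph{full} if $D(q,h)\in\mathcal D$ for all $1\le h\le n-|q|-3$.

\begin{lemma}\label{lem:grow}
Suppose that every $D(q,h)\in\mathcal D$ satisfies
\begin{itemize}
\item[\rm(G1)] if $h\ge2$, then $D(q,h-1)\in\mathcal D$;
\item[\rm(G2)] if $|q|\ge2$, then $q^-$ is full.
\end{itemize}
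Then a sequence of lens insertions in the starting sector creates exactly the edges of $\mathcal D$, once each. For every
full $q$, the resulting sector has among its faces the cap of $q$, the ladder $\Lambda'(q)$, and the ladder $\Lambda(qz)$
for each $z\in\{0,1\}$ such that $qz$ is not the prefix of an edge of $\mathcal D$.
\end{lemma}

\begin{proof}
Treat the prefixes in order of length. The starting sector contains $\Lambda(1)$. With $r=|q|+1$, the ladder $\Lambda(q)$
has order $(r+1,\dots,n-1)$. Moving $r+1$ to the right by $J$ swaps creates $D(q,1),\dots,D(q,J)$, and by (G1) we can
choose $J$ so that these are the required edges. If $q$ is full, then $r+1$ reaches the end of the order. The ladder then
consists of $\Lambda'(q)$ and the cap of $q$, and its side faces form $\Lambda(q0)$ and $\Lambda(q1)$. Of the faces present
before $q$ is treated, only those of $\Lambda(q)$ are destroyed. So by (G2) each ladder is present when it is needed, and
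the listed faces survive.
\end{proof}

\paragraph{Pairing necklaces.} Since vertices are created in pairs, we need perfect matchings on necklaces, including the
periodic ones. The next proof handles periodicity by passing to shorter necklaces, as Dhand \cite{Dha12} does for chain
decompositions.

\begin{lemma}\label{lem:match}
{\rm(a)} Let $\mathcal X$ be a set of words of a fixed odd length, closed under rotation. Suppose each $x\in\mathcal X$ has a
nonempty set $P(x)$ of positions, and that $P$ commutes with rotation. Suppose that flipping any one position of $P(x)$
gives a word $x'\in\mathcal X$ with $P(x')=P(x)$. Then the necklaces of $\mathcal X$ can be partitioned into pairs
represented by such words $x,x'$.

{\rm(b)} For odd $d$, the necklaces of length $d$ can be partitioned into pairs so that one pair is represented by the edge
$0^{d-1}\s$ and every other pair by an edge of the form $u\s1$.
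\end{lemma}

\begin{proof}
We first show that (a) follows from the cases $d\le\max_x|P(x)|$ of (b). Let $x^\circ$ be $x$ with stars at $P(x)$. Let
$P'(x)$ consist of those $p\in P(x)$ for which $x^\circ$, read cyclically from $p$, is lexicographically least. Then $P'$
also satisfies the hypotheses. By repeating this replacement we may assume $P'=P$. Now $x^\circ$ is a rotation of
$(\s w)^d$ for a binary word $w$, and $d=|P(x)|$ is odd. The necklaces that have a given $x^\circ$, up to rotation,
correspond bijectively to the necklaces of length $d$, so (b) pairs them.

We prove (b) by induction on $d$. Pair the necklaces $0^{d-i}1^i$ by matching $i=2t$ with $i=2t+1$. These pairs have the
required forms after rotation. Cut any other cyclic word $x$ into pieces $0^a1^b$ with $a,b\ge1$. From each piece of odd
length put into $P(x)$ its last 0 if $b$ is odd, and its first 1 if $b$ is even. Flipping such a position changes neither
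the cuts nor $P(x)$, and the position is followed by a 1. As $1\le|P(x)|\le d/3$, the first paragraph and induction finish
the proof.
\end{proof}

For $n=3$ and $5$ the starting sector is already complete. For $n=7$, create $D(1,h)$ for $h=1,2,3$, and then create
$1\s01010$ by swapping 5 and 6 in $\Lambda'(1)$. This gives a complete sector. From now on $n\ge9$.

\section{The regular necklaces}\label{sec:regular}
We construct a set $\mathcal D$ that satisfies (G1) and (G2) and covers all the remaining necklaces except those of two
explicit kinds.

\paragraph{Cells.} A \emph{cell} is a word $1^j0^ly0$ with $j\ge1$, $l\ge0$ and $y\in\{0,1\}$. It has \emph{shape} $(j,l)$,
\emph{size} $j+l+2$ and \emph{free bit} $y$. If $y=1$ and $l\ge1$, the cell is a block followed by the block $10$, and we
call it \emph{split}. The other cells are exactly the blocks of length at least 3.

Every nonconstant cyclic word of odd length has a unique decomposition into cells. Indeed, it has a block of length at
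least 3, and each such block must begin a cell. A maximal run of blocks $10$ must be paired off from the right into cells
$1010$, and if one block is left over it joins the block before the run. In the same way, a linear concatenation of blocks
is uniquely $(10)^\varepsilon$ followed by cells, with $\varepsilon\in\{0,1\}$. The \emph{code} of a necklace is the cyclic
sequence of its cell sizes. By uniqueness, replacing a cell by another of the same size moves no cell boundary.

The necklaces with one cell are exactly the nonconstant ones in the starting sector. In a necklace with at least two cells,
\emph{mark} a cell and rotate the word so that the first block of that cell comes last. We get
\[
V1^h0^k,\qquad V=(10)^\varepsilon C_1\cdots C_p=qz0,
\]
where $C_1,\dots,C_p$ are the other cells, $z$ is the free bit of $C_p$, and $\varepsilon=1$ exactly when the marked cell is
split. So a marked necklace determines an edge $D(q,h)$. Its two ends differ in the free bit of the cell before the marked
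one.

\paragraph{Shortening the prefix.} Suppose $|q|\ge2$. We compute the code of the ends of the edges $D(q^-,h')$, marking the
cell that begins with their last block. The result depends neither on $h'$ nor on the end chosen, and it is found by
decomposing $q0$. Write $[G]$ for the marked cell, of size $G$, and $4^r$ for $r\ge0$ cells of size 4. The code changes in
one of the following ways:
\begin{align*}
&\text{(M1)}& (\dots,a,[G])&\to(\dots,a-1,[G+1]), && a\ge4,\\
&\text{(M2)}& (\dots,a,4^r,3,[G])&\to(\dots,a+2,4^r,[G+1]), && a\ge3,\\
&\text{(M3)}& (\dots,a,4^r,3,[G])&\to(\dots,a-2,4^{r+1},[G+1]), && a\ge5,\\
&\text{(M4)}& (4^r,3,[G])&\to(4^r,[G+3])\ \text{ or }\ (4^{r+1},[G-1]).
\end{align*}
To see this, note that if $C_p$ has size at least 4, deleting $z$ leaves a cell, which gives (M1). Otherwise it leaves the
block $10$. This block can be regarded as standing to the left of the $r$ cells $1010$ that immediately precede it, where
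$r$ is maximal. If a further cell stands there, the block is appended to that cell. This gives (M2) if the cell is not
split and (M3) if it is. In these three cases $\varepsilon$ is unchanged. If there is no further cell, we get (M4). Its
first outcome occurs when $\varepsilon=0$, and then $r\ge1$ because $|q|\ge2$. Its second outcome occurs when
$\varepsilon=1$, and then the new marked cell is not split.

\paragraph{Best cells.} Put $\delta=1/(4n)$, and let $\gamma(3)=1+\delta$, $\gamma(5)=\frac12$ and $\gamma(c)=0$ for $c\ge6$.
Suppose a cell of size $g$ is followed cyclically by $t\ge0$ cells of size 4 and then by a cell of size $c\ne4$, possibly
itself. Its \emph{score} is
\[
g+\gamma(c)+2t\delta .
\]
Here $2t\delta<\frac18$. Cells with equal scores have equal sizes, since the score involves an odd multiple of $\delta$
exactly when $c=3$. Call a cell \emph{large} if its size is at least 5. If the code has a large cell, the \emph{best} cells
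are those of maximum score. In that case some score is at least $5.5$, while cells of size 3 or 4 score less, so the best
cells are large. If the code consists of 3s and 4s and contains both, the best cells are
\begin{itemize}
\item[(i)] the 4s immediately preceded by two 3s, if there are any;
\item[(ii)] otherwise, the 4s preceded by a 4 and followed by a 3, if there are any;
\item[(iii)] otherwise, the 3s. In this case the code is $(4,3)$ repeated at least three times.
\end{itemize}
We shall not need best cells for the code $(3,\dots,3)$.

\begin{lemma}\label{lem:best}
If the marked cell is best before one of the changes {\rm(M1)--(M4)}, then it is the only best cell afterwards.
\end{lemma}

\begin{proof}
In case (i) the change is $(3,3,[4])\to(5,[5])$. As $n$ is odd, a further 3 remains. So the marked cell scores more than 6,
and the only other large cell scores $5.5$. In case (ii) the change is $(4,[4],3)\to(3,[5],3)$, and the marked cell is the
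only large one. In case (iii) it is $(3,4,[3])\to(3,3,[4])$, and the marked cell is the only one described in (i).

Now let $G\ge5$. In (M4) the size $G$ is even, so afterwards the marked cell is the only large one. In (M1)--(M3), let $A$ be
the cell of size $a$, and let $B$ be the nearest cell before $A$ whose size is not 4. Among the cells that are large
afterwards, only $A$, $B$ and the marked cell can have changed their scores. The new $\gamma$-term of $A$ is
$\gamma(G+1)=0$.

Suppose $B$ is not the marked cell. Then the marked score rises by exactly 1. The score of $A$ falls in (M1) and (M3), and
it rises by $1-\delta$ in (M2). The score of $B$ rises by less than $\frac12+\frac18$ unless the new size of $A$ is 3. That
happens only in (M1) with $a=4$ and in (M3) with $a=5$. In the first case the value of $t$ for $B$ drops by one, so the rise
is at most $1-\delta$. In the second the rise is $\frac12+\delta$. Thus the marked cell is the only best one.

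Suppose $B$ is the marked cell. Afterwards the code consists of $G+1$, the new size $a'$ of $A$, and 4s. It suffices to show
$a'\le G$, and since $n$ is odd it suffices to show $a'\le G+1$. If $a\le4$, then $a'\le6\le G+1$. If $a\ge5$, the old marked
score was less than $G+1$. The old score of $A$ was at least $a$ in (M1), and more than $a+1$ in (M2) and (M3). Hence
$a\le G$ in (M1) and $a+1\le G$ in the other two cases, and $a'\le G+1$ follows.
\end{proof}

\paragraph{Candidates.} A necklace with at least two cells is \emph{exceptional} if
\begin{itemize}
\item[(X1)] all its cells have the same shape $(m-2,0)$, so that $m$ and $n/m$ are odd and at least 3; or
\item[(X2)] its code is $(3,\dots,3,6)$, $(3,\dots,3,5,4)$ or $(3,\dots,3,4,5)$, and its large cell is split. For $n=9$ the
last two codes are both $(5,4)$.
\end{itemize}
The other necklaces with at least two cells are \emph{regular}. The \emph{candidates} of a regular necklace are the cells
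selected as follows.
\begin{enumerate}
\item Among the best cells keep those whose shape $(j,l)$ has the least $j$. If all cells of the necklace are kept, stop.
\item Discard each kept cell that is immediately followed by a cell kept in step 1.
\item If some remaining cell has free bit 0, discard those with free bit 1.
\end{enumerate}
There is one \emph{special rule}, which overrides these steps. If one cell has shape $(m-3,1)$ and all the others have
shape $(m-2,0)$, then the only candidate is the cell following the one of shape $(m-3,1)$. In this situation $m\ge5$, there
are at least three cells, and all of them are best.

Candidates always exist and are best. Flip the free bit of a cell that immediately precedes a candidate. The shapes are
unchanged, and step 2 ensures that step 3 does not read this bit. The necklace stays regular, because for the codes in (X2)
the large cell is the only candidate, so its own free bit is not flipped. Hence the candidates are unchanged.

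We may therefore apply Lemma~\ref{lem:match}(a), taking for $P(x)$ the positions of these free bits. It partitions the
regular necklaces into pairs. Each pair is represented by the edge $D(q,h)$ obtained by marking a suitable candidate. Choose
one such edge for each pair, and let $\mathcal D$ be the set of chosen edges. We shall use repeatedly the following
consequence: \emph{if a regular necklace has only one candidate, the edge obtained by marking it lies in $\mathcal D$.}

\begin{lemma}\label{lem:closed}
The set $\mathcal D$ satisfies {\rm(G1)} and {\rm(G2)}.
\end{lemma}

\begin{proof}
Let $x$ be an end of $D(q,h)\in\mathcal D$, with its marked candidate.

For (G1), let $h\ge2$ and let $x'$ be the corresponding end of $D(q,h-1)$. It has the same code as $x$, and its marked cell
is split exactly when that of $x$ is. So $x'$ is not of type (X2). We show that it is regular and that its marked cell is
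its only candidate.

Suppose first that the marked cell of $x$ has $l=0$ and $y=1$. Then $x'$ has the same shapes, with this free bit changed to
0, so it is regular. If the special rule applies, we are done. Otherwise the selection did not stop at step 1, since $x$ is
not of type (X1). All cells that reached step 3 in $x$ had free bit 1. So in $x'$ only the marked cell survives.

In all other cases the marked shape changes from $(j,l)$ to $(j-1,l+1)$, so $x'$ is not of type (X1). The special rule does
not apply to $x'$, since then $x$ would be of type (X1). If it did not apply to $x$ either, step 1 keeps only the marked cell
of $x'$. If it did, step 1 keeps two consecutive cells out of at least three, and step 2 leaves the second, which is the
marked one.

For (G2), let $x'$ be an end of any $D(q^-,h')$. By Lemma~\ref{lem:best} its marked cell is its only best cell. In
particular its cells do not all have the same size. It remains only to show that $x'$ is not of type (X2). Suppose that it
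is, so that its marked cell is split and has size 6 or 5. If the size is 6, the preceding cell has size 3, so the change was
(M1). Then $x$ has code $(3,\dots,3,4,[5])$ with the marked cell split, contrary to regularity. If the size is 5, the change
was not (M4), so $G=4$ and $x$ falls under (i) or (ii). But (i) produces two 5s, and (ii) produces a 5 between two 3s.
Neither occurs in (X2).
\end{proof}

By Lemma~\ref{lem:grow} we now have a sector with square faces that lacks only the exceptional necklaces.

\section{The exceptional necklaces}\label{sec:exceptional}
Exceptional necklaces exist only for composite $n$. We insert them using the faces that Lemma~\ref{lem:grow} leaves intact.
For $n=md$, reading the free bits identifies the necklaces of type (X1) and cell size $m$ with the binary necklaces of
length $d$. We pair these by Lemma~\ref{lem:match}(b).

\paragraph{Cells of size $m\ge5$.} Consider one pair, written $y_1\cdots y_{d-2}\s1$ or $0^{d-1}\s$. In the second case put
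$y_1=\dots=y_{d-2}=0$. Let
\[
U=(1^{m-2}y_10)\cdots(1^{m-2}y_{d-2}0),\qquad q=U1^{m-3}.
\]
The ends of $D(q,h)$ have code $(m,\dots,m,m-1,[m+1])$. They are regular and the marked cell is the only best one, so $q$ is
full. The ends of $D(q0,h)$ have all cells of size $m$, and the cell before the marked one has shape $(m-3,1)$. The marked
cell is the only candidate: by the special rule if $h\ge m-2$, by step 2 if $h=m-3$, and by step 1 if $h<m-3$. So $q0$ is
full. The prefix $q00$ gives the code $(m,\dots,m,m+1,[m-1])$, whose marked cell is not best, so this prefix does not occur
in $\mathcal D$.

Hence the caps of $q$ and $q0$ and the ladders $\Lambda'(q)$ and $\Lambda(q00)$ are present. They permit either of the
following lens insertions.
\begin{center}
\begin{tabular}{llll}
\toprule
pair & face $E^-\cup E$ & face $E\cup E^+$ & edge created\\
\midrule
$y_1\cdots y_{d-2}\s1$ & $q0\s\s1^{m-1}0$ & $q\s\s1^{m}0$ & $U\,(1^{m-2}\s0)(1^{m-2}10)$\\
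$0^{d-1}\s$ & $q00\s1^{m-2}\s0$ & $q\s01^{m-1}\s0$ & $U\,(1^{m-2}00)(1^{m-2}\s0)$\\
\bottomrule
\end{tabular}
\end{center}
We perform the appropriate insertion for every pair and every divisor $m$ of $n$ with $5\le m<n$. No face is used twice.
Indeed, for a fixed $m$ the pairs in the first row have different words $q$, and there is only one pair in the second row.
Different odd values of $m$ give different lengths $|q|=n-m-3$ and $|q0|=n-m-2$.

If $3\nmid n$, the sector is now complete. Assume from now on that $n=3d$. The ladders $\Lambda'(q)$ used below are still
intact, because their prefixes do not begin with $111$, whereas all those used above do.

\paragraph{The codes $(3,\dots,3,6)$ and $(3,\dots,3,5,4)$.} For each choice of bits $y_1,\dots,y_{d-3}$ let
\[
q=(1y_10)\cdots(1y_{d-3}0)\,1 .
\]
The ends of $D(q,h)$ have code $(3,\dots,3,[6])$ with the marked cell not split, so $q$ is full. Number the last six
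positions $1,\dots,6$. Then $\Lambda'(q)$ has order $12345$. Perform the seven swaps in the left half of
Table~\ref{tab:swaps}. Each creates the edge $q\s0w$, with $w$ as listed.

The first three words $w$ are the split cells of size 6. The other four are $10$ followed by each of the four cells of size
4, and here $1\s010$ runs through the split cells of size 5. As the $y_i$ vary, we obtain each necklace of type (X2) with one
of these two codes exactly once.

\begin{table}[ht]
\centering
\begin{tabular}{ccc@{\qquad\qquad}cc}
\toprule
swap & new order & $w$ & new order & $w$\\
\midrule
1 & 12354 & 111010 & 124356 & 1101000\\
2 & 12534 & 110010 & 124536 & 1101100\\
3 & 15234 & 100010 & 124563 & 1101110\\
4 & 15324 & 101010 & 124653 & 1101010\\
5 & 13524 & 101000 & 142653 & 1001000\\
6 & 13542 & 101110 & 146253 & 1001010\\
7 & 13452 & 101100 & 146523 & 1001110\\
8 & & & 145623 & 1001100\\
\bottomrule
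\end{tabular}
\caption{Swaps in $\Lambda'(q)$, starting from the order $12345$ (left) and $123456$ (right). Each swap creates the edge
$q\s0w$.}
\label{tab:swaps}
\end{table}

\paragraph{Cells of size 3.} Keep the same words $q$. For either value of a bit $b$, swaps 4 and 6 have left the side faces
\[
qb0\,1\s\s010\qquad\text{and}\qquad qb0\,1\s1\s10 .
\]
A lens insertion at their common edge creates $qb0\,1\s0\,110$, whose free bits are $y_1\cdots y_{d-3}b\s1$. We insert in
this way every pair of the form $u\s1$, and different pairs use different faces. The one remaining pair can be written
$0^{d-3}\s00$. It is inserted in the ladder with all $y_i=0$ by the further swap $13452\to14352$, which creates
$q\s0\,100\,100$.

\paragraph{The code $(3,\dots,3,4,5)$.} For $d=3$ this code has already been treated. For $d\ge5$ and each choice of bits
$y_0,\dots,y_{d-5}$ let
\[
q=(1y_0010)(1y_10)\cdots(1y_{d-5}0)\,1 .
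\]
The ends of $D(q,h)$ have code $(5,3,\dots,3,[7])$. The marked cell is the only best one, so $q$ is full. Number the last
seven positions $1,\dots,7$ and perform in $\Lambda'(q)$ the eight swaps in the right half of Table~\ref{tab:swaps}. The
words $w$ there are all the concatenations of a cell of size 3 and a cell of size 4. So each remaining necklace of type
(X2) is created exactly once.

The sector is now complete, and all its inner faces are squares. Proposition~\ref{prop:sector} gives
Theorem~\ref{thm:simple} for odd $n$.

\section{An even number of curves}\label{sec:even}
For $n=2$, the sector consisting of one square gives a simple family with $M(2)=4$ regions. Let $n\ge4$ be even, and suppose
that $C_0,\dots,C_{n-1}$ is a simple symmetric independent family with $M(n)$ regions. Here $C_i$ is $C_0$ rotated by
$2\pi i/n$ about the origin. We derive a contradiction, which completes the proof of Theorem~\ref{thm:simple}.

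\paragraph{The origin is inside every curve.} We recall the argument for Gr\"unbaum's bound. By independence any two curves
meet, so every bounded region is simply connected. A bounded region that is fixed by a nontrivial rotation therefore
contains the origin. It is then fixed by all $n$ rotations, and its label is constant. So each nonconstant necklace accounts
for at least $n$ regions. With only $M(n)$ regions in all, exactly one region lies inside all the curves. That region is
fixed by the rotations, so it contains the origin.

\paragraph{The number $N_n$ is even.} Write $n=2^am$ with $m$ odd, and consider the term $\varphi(d)2^{n/d}$ of $nN_n$, where
$d=2^bd'$ with $d'$ odd. If $b=0$, it is divisible by $2^{a+1}$. If $b\ge1$, its 2-adic valuation is at least
$b-1+2^{a-b}m/d'$, and it is larger when $d'>1$. So the term is divisible by $2^{a+1}$ unless $m=1$ and $b\in\{a-1,a\}$. If
$m=1$, then $a\ge2$, and each of these two terms equals $2^a$. Hence $2^{a+1}$ divides $nN_n$.

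\paragraph{Opposite curves.} By Euler's formula there are $M(n)-2=n(N_n-2)$ crossings. So $C_0$ carries $2(N_n-2)$ of them,
which is a multiple of 4. For $0<i<n/2$, the curve $C_0$ crosses $C_i$ and $C_{n-i}$ the same even number of times. As
$C_{n/2}=-C_0$, we obtain
\[
|C_0\cap(-C_0)|\equiv0\pmod 4 .
\]
On the other hand, the unordered pairs $\{p,p'\}$ of points of $C_0$ form a M\"obius band, whose boundary is given by
$p=p'$. Map this band to the plane by $F(\{p,p'\})=p+p'$. The zeros of $F$ are the pairs $\{p,-p\}$ with
$p\in C_0\cap(-C_0)$. Each zero has local degree $\pm1$, because the two curves cross there. Along the boundary, $F$ winds
once around the origin. Remove a small disc about each zero. Then $F/|F|$ maps a compact surface to the circle, so its
degrees on the boundary components have an even sum. The number of zeros is therefore odd. This means that
$|C_0\cap(-C_0)|\equiv2\pmod4$, a contradiction. \qed

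\section{Properties}
In each family constructed here, a nonconstant word of least period $p$ labels exactly $n/p$ regions, and each constant word
labels one. So the only disconnected intersections are those that the symmetry forces to be disconnected. For prime $n$
there are none, and the families of Theorem~\ref{thm:simple} are simple symmetric Venn diagrams.

The smallest odd composite case is $n=9$, with $M(9)=524$. Of the 58 nonconstant necklaces, 14 lie in the starting sector.
Another 26 are regular, and they are created from the prefixes $1$, $10$ and $11$. The seven swaps in $\Lambda'(1)$ create
the 14 of type (X2), and two more lens insertions create the 4 of type (X1).

For even $n\ge4$, Theorem~\ref{thm:simple} shows that a simple symmetric independent family needs more than $M(n)$ regions.
We have not determined how many more.

\section*{Tool and computational resource disclosure}
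This note was written by Claude (Anthropic). The proofs use no computer calculation and have not been formally verified.

\end{document}
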